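\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newcommand\CC{\mathbb C}\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}\newcommand\PP{\mathbb P}
\newcommand\fg{\mathfrak g}\newcommand\fb{\mathfrak b}
\newcommand\fu{\mathfrak u}\newcommand\ft{\mathfrak t}
\newcommand\K{\mathcal K}\newcommand\F{\mathcal F}\newcommand\Pol{\mathcal P}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Ad{Ad}\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\ord{ord}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exple}{Example}

\begin{document}

\title{Beyond multiplicity one: a bound for all the\\ structure constants of $G/B$}
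\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a complex semisimple group. Francone and Ressayre proved that the nonzero structure constants of the Belkale--Kumar product on $H^*(G/B,\ZZ)$ equal one. We show that every structure constant of the cup product is at most the Kostant partition function of a defect, which vanishes in the Belkale--Kumar case. This follows from a stronger inequality for the Langlands dual Lie algebra: moving the weights of a tensor product multiplicity by the dot action multiplies it by at least a Schubert structure constant. The proof is the same in all types.
\end{abstract}

\section{Introduction}

Let $G$ be a complex semisimple group of adjoint type, with opposite Borel subgroups $B$ and $B^-$, maximal torus $T=B\cap B^-$ and Weyl group $W$. For $w\in W$, let $\sigma_w\in H^{2\ell(w)}(G/B,\ZZ)$ be the class of $\overline{B^-wB/B}$, and let $\Phi(w)=\Phi^+\cap w^{-1}\Phi^-$ be the inversion set of $w$. Write
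\[
\sigma_{u_1}\cdots\sigma_{u_n}=\sum_{w\in W}c_{u_1\dots u_n}^w\,\sigma_w .
\]
The Belkale--Kumar product \cite{BK} retains the terms of $\sigma_u\sigma_v$ for which $\Phi(w)=\Phi(u)\sqcup\Phi(v)$. In our indexing, which is by codimension, the main theorem of Francone and Ressayre \cite[Theorem~1]{FR} reads
\begin{equation}\label{eq:FR}
\Phi(w)=\Phi(u)\sqcup\Phi(v)\quad\Longrightarrow\quad c_{uv}^w=1 .
\end{equation}
We extend this to an estimate with no hypothesis on $(u,v,w)$. Define the \emph{defect}
\[
\delta_{uv}^w=\sum_{\alpha\in\Phi(w)}\alpha^\vee-\sum_{\alpha\in\Phi(u)}\alpha^\vee-\sum_{\alpha\in\Phi(v)}\alpha^\vee .
\]
Let $\K(\gamma)$ be the number of ways of writing $\gamma$ as an unordered sum of positive coroots.

\begin{theo}\label{th:bound}
For all $u,v,w\in W$, we have $c_{uv}^w\leq\K(\delta_{uv}^w)$.
\end{theo}

Under the hypothesis of \eqref{eq:FR} the defect is zero, and $\K(0)=1$. The bound is also attained by arbitrarily large structure constants (Example~\ref{ex:sharp}).

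Theorem~\ref{th:bound} is a consequence of our main result, which involves the Langlands dual Lie algebra $\fg^\vee$. Its weights lie in $\ft=\operatorname{Lie}T$, and its roots are the coroots of $G$. Let $\rho$ be half the sum of the positive coroots, and put $w\cdot\theta=w(\theta+\rho)-\rho$. For $\theta\in\ft$, let $L(\theta)$ be the simple $\fg^\vee$-module of highest weight $\theta$. A vector is \emph{singular} if the positive root vectors kill it. Set
\[
m(\theta_1,\dots,\theta_n;\theta)=\dim\{\text{singular vectors of weight $\theta$ in }L(\theta_1)\otimes\cdots\otimes L(\theta_n)\}.
\]
Dominant weights are always assumed integral. For them, $m$ is the usual tensor product multiplicity.

\begin{theo}\label{th:main}
Let $n\geq2$, let $u_1,\dots,u_n,w\in W$, and let $\lambda_1,\dots,\lambda_n,\nu$ be dominant weights of $\fg^\vee$. Then
\[
c_{u_1\dots u_n}^w\; m(\lambda_1,\dots,\lambda_n;\nu)\ \leq\ m(u_1^{-1}\cdot\lambda_1,\dots,u_n^{-1}\cdot\lambda_n;\,w^{-1}\cdot\nu).
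\]
\end{theo}

Section~\ref{sec:conseq} gives applications to multiplicity one, to bounds that do not depend on the rank, and to tensor products. They are proved in Section~\ref{sec:pfcoro}.

\medskip

Before \cite{FR}, statement \eqref{eq:FR} had been obtained in type A by Richmond \cite{Ric} and in the classical types by Dimitrov and Roth \cite{DR2}. For Grassmannians, Belkale \cite{Bel} and Mukhin, Tarasov and Varchenko \cite{MTV} attach linearly independent vectors in a tensor product to the points of a transverse Schubert intersection. Theorem~\ref{th:main} is in the same spirit, but applies to every Schubert problem on $G/B$.

\medskip

The proof uses the Gaudin model. Mukhin and Varchenko \cite{MV} and Frenkel \cite{Fr1} showed that a flag, together with a horizontal rational curve in the flag variety, gives a solution of the Bethe equations of $\fg^\vee$. We combine this construction with Rybnikov's count of such curves \cite{Ryb} and Varchenko's theorem on Bethe vectors \cite{Va1}. The obstacle is that the flags along a given curve need not be general enough for Schubert calculus. Already in type A, osculating flags can give intersections of excess dimension \cite{RSSS}. We therefore add many ramification points to reach general position, and remove them afterwards by a limit argument. No result of \cite{FR} is used.

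\section{Some consequences of Theorems~\ref{th:bound} and \ref{th:main}}\label{sec:conseq}

Let $\alpha_1,\dots,\alpha_r$ be the simple roots, and write $i\sim j$ if $\alpha_i$ and $\alpha_j$ are joined in the Dynkin diagram. Write $\delta_{uv}^w=\sum_i d_i\alpha_i^\vee$ and $d=\sum_i d_i$. By Theorem~\ref{th:bound}, $c_{uv}^w=0$ unless all the $d_i$ are nonnegative, and we assume that they are.

\subsection{Multiplicity one}

\begin{coro}\label{cor:one}
If $d_id_j=0$ whenever $i\sim j$, then $c_{uv}^w\in\{0,1\}$. In particular, \eqref{eq:FR} holds.
\end{coro}

\begin{exple}\label{ex:sharp}
Take $G$ of type $B_2$ or $G_2$, with $\alpha_1$ long, and let $k=-\langle\alpha_1,\alpha_2^\vee\rangle\in\{2,3\}$. For $u=v=s_1$ and $w=s_2s_1$, Chevalley's formula gives $c_{uv}^w=k$. The defect is $(k-1)\alpha_1^\vee+\alpha_2^\vee$, and it has exactly $k$ partitions. So Theorem~\ref{th:bound} is an equality here. Products of these groups give equality with any value $2^a3^b$.

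The case $k=2$ shows that Corollary~\ref{cor:one} cannot be extended to the sum of two adjacent simple coroots. The use of coroots is also necessary: the defect formed with roots would be $\alpha_2$.
\end{exple}

\subsection{A bound independent of the rank}

\begin{coro}\label{cor:exp}
With the product taken over the edges of the Dynkin diagram, counted without multiplicity,
\[
c_{uv}^w\leq\prod_{i\sim j}\binom{d_i+d_j}{d_i}\leq 8^{d}.
\]
\end{coro}

\begin{exple}
In type $A_5$, the Littlewood--Richardson coefficient $c_{21,21}^{321}=2$ has defect $\alpha_1^\vee+\alpha_2^\vee+\alpha_4^\vee+\alpha_5^\vee$. This defect has four partitions, so Theorem~\ref{th:bound} is not always an equality. Placing $k$ copies of the example in a Levi subgroup of $\mathrm{PGL}_{6k}$ gives $d=4k$ and $c_{uv}^w=2^{d/4}$. Thus exponential growth in $d$ is the right order, even in type A. We do not determine the best base.
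\end{exple}

\subsection{Tensor product multiplicities}

\begin{coro}\label{cor:Horn}
For all $u,v,w\in W$ and all dominant weights $\lambda,\mu,\nu$ of $\fg^\vee$,
\[
c_{uv}^w\;m(\lambda,\mu;\nu)\leq\K\big(u^{-1}\lambda+v^{-1}\mu-w^{-1}\nu+\delta_{uv}^w\big).
\]
No value of the function $\K$ can be lowered in this statement.
\end{coro}

For $u=v=w=1$ this is a classical bound. If the left side is nonzero, replacing the weights by large multiples shows that $u^{-1}\lambda+v^{-1}\mu-w^{-1}\nu$ lies in the cone spanned by the positive coroots. These are the Horn-type inequalities of Berenstein and Sjamaar \cite{BS}. If this vector and the defect both vanish, we recover the fact that cohomological components have multiplicity one \cite{DR1}.

\section{Overview of the proof of Theorem~\ref{th:main}}

Put $c=c_{u_1\dots u_n}^w$. The objects below are defined in the next three sections.

\begin{itemize}
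\item[A.] We tensor both modules in Theorem~\ref{th:main} with $N$ copies of each fundamental module. This gives two spaces of singular vectors, $V$ for the left side and $V'$ for the right side. The Gaudin Hamiltonians act on both.
\item[B.] An eigenbasis of $V$ is indexed by horizontal curves $\varphi:\PP^1\to G/B^-$. The values of $\varphi$ at $n+1$ marked points define a Schubert problem.
\item[C.] For large $N$ and general parameters, this problem has $c$ transverse solutions, each in general position with respect to the rest of the curve (Proposition~\ref{prop:general}).
\item[D.] Each solution gives an eigenvector in $V'$ with the eigenvalues attached to $\varphi$. Transversality makes these vectors linearly independent (Proposition~\ref{prop:nondeg}).
\item[E.] In a limit, the Hamiltonians become Casimir operators. We find a joint eigenvalue whose multiplicities in $V$ and $V'$ are the two numbers $m$ of the theorem.
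\end{itemize}

\noindent\textbf{Notation.} Both sides of Theorem~\ref{th:main} are multiplicative over the simple factors of $G$, so we assume that $G$ is simple. Let $U$ and $U^-$ be the unipotent radicals of $B$ and $B^-$. Gothic letters denote Lie algebras, and $(\,,)$ is the Killing form of $\fg$. Fix nonzero vectors $e_j\in\fg_{\alpha_j}$, and let $(\varpi_j)$ be the basis of $\ft$ dual to $(\alpha_j)$. An integral weight $\mu$ of $\fg^\vee$ is a one-parameter subgroup $s\mapsto s^\mu$ of $T$. We put $\mu^*=-w_0\mu$, where $w_0$ is the longest element of $W$. The ring of dual numbers is $\CC[\eps]$.

Let $\fg=\bigoplus_k\fg_k$ be the grading by height. If $e=\sum_j a_je_j$ with all $a_j\neq0$, then $\mathfrak{sl}_2$-theory shows that
\begin{equation}\label{eq:sl2}
\ad e:\fg_k\to\fg_{k+1}\quad\text{is injective for $k<0$ and surjective for $k\geq0$.}
\end{equation}

\section{Horizontal curves}

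The lemmas of this section are versions of known facts on Miura opers \cite{Fr1,MV}. We prove them in the form needed later.

\subsection{Counting the curves}

A morphism $\varphi:\PP^1\to G/B^-$ is \emph{horizontal} if its local holomorphic lifts $g(s)\in G$ satisfy
\[
g^{-1}g'\in\sum_j c_j(s)e_j+\fb^-,
\]
with no $c_j$ identically zero. A change of lift or of coordinate multiplies each $c_j$ by a unit. The \emph{ramification} at $p$ is the dominant weight $\Lambda_p=\sum_j\ord_p(c_j)\varpi_j$.

The definition makes sense over $\CC[\eps]$, where ramification $\Lambda_p$ means that $c_j$ is a unit times $s^{\langle\alpha_j,\Lambda_p\rangle}$, for a coordinate $s$ centred at $p$. We call $\varphi$ \emph{rigid} if every horizontal deformation over $\CC[\eps]$, with the same ramification at the same points, has the form $(1+\eps\xi)\varphi$ with $\xi\in\fg$.

\begin{theo}[Rybnikov]\label{th:Ryb}
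Let $S\subset\RR$ be finite, and let $(\Lambda_p)_{p\in S}$ and $\Lambda$ be dominant weights. The horizontal curves with ramification $\Lambda_p$ at $p\in S$, $\Lambda^*$ at $\infty$ and $0$ elsewhere form exactly $m((\Lambda_p)_{p\in S};\Lambda)$ orbits under $G$. All of them are rigid.
\end{theo}

This is the Main Theorem of \cite{Ryb}, with its corollary for real points in \cite[Section~3]{Ryb}. Indeed, horizontal curves modulo $G$ are the monodromy-free $G$-opers, and the ramification at $\infty$ records the weight of the singular vector \cite{Fr2}. Rybnikov identifies the ring of functions on the scheme of these opers with the image of the Gaudin algebra acting on singular vectors. For real points the action has simple spectrum. So the scheme is reduced and has the stated number of points.

\subsection{A curve and a flag}

For $F=gB^-\in G/B^-$ and $x\in W$, consider the Schubert cell
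\[
X^x(F)=gB^-xB/B\subset G/B,
\]
of codimension $\ell(x)$. Given a horizontal curve $\varphi$ and a point $z\in G/B$, define the \emph{position} $x_p\in W$ and the weight $\theta_p$, for $p\in\PP^1$, by
\[
z\in X^{x_p}(\varphi(p)),\qquad \theta_p=x_p^{-1}\cdot\Lambda_p .
\]
The next lemma only involves the germ of $\varphi$ at $p$.

\begin{lemma}\label{lem:local}
Let $s$ be a coordinate centred at $p$. Put $x=x_p$, $\mu=\Lambda_p+\rho$ and $\eta=x^{-1}\mu$. Choose $g\in G$ with $\varphi(p)=gB^-$ and $z=g\dot xB$. There are $U$-valued maps $\tilde k$ and $\tilde y$, holomorphic at $0$, such that for $s\neq0$
\[
\varphi(s)=g\,s^{\mu}\tilde k(s)B^-=g\dot x\,s^{\eta}\tilde y(s)B^- .
\]
The map $y=s^\eta\tilde ys^{-\eta}$ satisfies $y^{-1}y'=\sum_j\psi_je_j$, with $\ord_0\psi_j=\langle\alpha_j,\theta_p\rangle$.
\end{lemma}

\begin{proof}
Write $\varphi(s)=gk(s)B^-$ with $k(s)\in U$ and $k(0)=1$. Then $k^{-1}k'=\sum_j c_je_j$. In the expansion of $k$ by iterated integrals, the coefficient of $e_{j_1}\cdots e_{j_l}$ vanishes to order $\langle\alpha_{j_1}+\dots+\alpha_{j_l},\mu\rangle$. Hence $\tilde k=s^{-\mu}ks^\mu$ is holomorphic. The logarithmic derivative of $s^\mu\tilde k=ks^\mu$ gives
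\begin{equation}\label{eq:logder}
\Ad(\tilde k^{-1})\mu+s\,\tilde k^{-1}\tilde k'=\mu+\sum_j s^{1-\langle\alpha_j,\mu\rangle}c_je_j .
\end{equation}
Setting $s=0$, we find that
\begin{equation}\label{eq:open}
\Ad(h^{-1})\mu\in\sum_j\CC^*e_j+\fb^-\qquad\text{for all }h\in\tilde k(0)B^- .
\end{equation}
By the Bruhat decomposition we may take $h=\dot xy_0\dot x'$, with $y_0\in U$ and $x'\in W$. Then $\Ad(h^{-1})\mu\in\Ad(\dot x')^{-1}\fb$. So \eqref{eq:open} forces $x'\alpha_j>0$ for all $j$, that is, $x'=1$. Thus $\tilde k(0)B^-$ lies in the open set $\dot xUB^-/B^-$, and $\tilde kB^-=\dot x\tilde yB^-$ with $\tilde y$ holomorphic.

Since $\varphi$ is horizontal, $y^{-1}y'$ has the form $\sum_j\psi_je_j$. Identity \eqref{eq:logder} holds with $(\tilde y,\eta,\psi_j)$ in place of $(\tilde k,\mu,c_j)$. By \eqref{eq:open} for $h=\dot x\tilde y(0)$, each $s^{1-\langle\alpha_j,\eta\rangle}\psi_j$ is a unit. Finally $\eta-\rho=\theta_p$.
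\end{proof}

In particular, $x_p=1$ for all but finitely many $p$. Let $t$ be the coordinate on $\CC\subset\PP^1$, and write $z=hB$. Then $\varphi(t)=h\,y(t)B^-$ for a rational map $y$ to $U$, and the lemma gives
\begin{equation}\label{eq:Psi}
y^{-1}y'=\sum_j\Psi_je_j,\qquad \Psi_j=a_j\prod_{p\in\CC}(t-p)^{\langle\alpha_j,\theta_p\rangle},\qquad a_j\in\CC^* .
\end{equation}
Another choice of $h$ multiplies $hy$ on the right by a constant element of $T$, and only changes the constants $a_j$. The form $\Psi_j\,dt$ has degree $-2$, so $\sum_{p\in\PP^1}\theta_p=-2\rho$. It follows that
\begin{equation}\label{eq:sum}
\sum_{p\in\CC}\theta_p=w^{-1}\cdot\Lambda\qquad\text{if }\Lambda_\infty=\Lambda^*\text{ and }x_\infty=w_0w .
\end{equation}
For $p\in\CC$, set
\begin{equation}\label{eq:E}
E_p=\sum_{q\in\CC\setminus\{p\}}\frac{(\theta_p,\theta_q)}{p-q}.
\end{equation}

\begin{lemma}\label{lem:E}
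\begin{enumerate}
\item The numbers $E_p$ depend on $\varphi$ but not on $z$. Moreover, $E_p=0$ if $\Lambda_p=0$.
\item The family $(\theta_p)_{p\in\CC}$ determines the $G$-orbit of the pair $(\varphi,z)$, and $\varphi$ has trivial stabilizer in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e=\sum_je_j$. Call a rational lift $g(t)$ of $\varphi$ \emph{normalized} if $a=g^{-1}g'$ lies in $e+\fb^-$. Since $G$ is adjoint, any other normalized lift is $g\exp\xi$, with $\xi(t)\in\fu^-$. Let $\xi_{-1}$ be the component of $\xi$ in $\fg_{-1}$. Passing to $g\exp\xi$ adds $(e,\xi_{-1}')$ to $\frac12(a,a)$, and adds $(\rho,[e,\xi_{-1}])=(e,\xi_{-1})$ to $(\rho,a)$. Hence the function $\frac12(a,a)-(\rho,a')$ depends only on $\varphi$.

Define $\tau(t)\in T$ by $\alpha_j(\tau)=\Psi_j$. The lift $hy\tau$ is normalized, with $a=e+\sum_p\theta_p/(t-p)$. So the residue of the above function at $p$ is $E_p$. If $\Lambda_p=0$, a general $z$ gives $\theta_p=0$. This proves (i).

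The first part of (ii) follows from \eqref{eq:Psi}, since the constants $a_j$ and the initial value of $y$ can be changed by an element of $B$. If $k\in G$ fixes $\varphi$ and $g$ is a normalized lift, then $kg$ is also one. So $\xi=\log(g^{-1}kg)$ takes values in $\fu^-$, and $\xi'+[a,\xi]=0$. If $\xi$ were nonzero, its component of largest height would commute with $e$, contradicting \eqref{eq:sl2}.
\end{proof}

\subsection{Removable singularities}

\begin{lemma}\label{lem:remove}
Work over $\CC$ or $\CC[\eps]$, near $s=0$, and fix an index $i$. Suppose that each $\psi_j$ is a unit times $s^{-\langle\alpha_j,\alpha_i^\vee\rangle}$, and that $\psi_i$ has zero residue. Then every solution of $y^{-1}y'=\sum_j\psi_je_j$ is meromorphic, and $yB^-$ extends to a horizontal germ which is unramified at $0$.
\end{lemma}

\begin{proof}
Let $f$ be a primitive of $\psi_i$, so that $sf$ is a unit. Let $b\in B^-$ be the image of $\left(\begin{smallmatrix}f&0\\-1&1/f\end{smallmatrix}\right)$ under the homomorphism $\mathrm{SL}_2\to G$ attached to $e_i$. A direct computation gives
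\[
(yb)^{-1}(yb)'=\sum_jf^{-\langle\alpha_j,\alpha_i^\vee\rangle}\psi_je_j .
\]
All the coefficients are units, so $yb$ is a holomorphic lift with the required properties.
\end{proof}

\section{From Schubert intersections to singular vectors}

\subsection{Bethe vectors}

Fix a finite set $S\subset\CC$ and weights $(\theta_p)_{p\in S}$. Let $\Omega\in\fg^\vee\otimes\fg^\vee$ be the invariant tensor that acts by $(\theta,\theta')$ on a product of highest weight vectors of weights $\theta$ and $\theta'$. The \emph{Gaudin Hamiltonians}
\[
H_p=\sum_{q\in S\setminus\{p\}}\frac{\Omega_{pq}}{p-q}\qquad(p\in S)
\]
act on $\bigotimes_{p\in S}L(\theta_p)$ and commute with $\fg^\vee$.

Consider a finite set $S'\subset\CC\setminus S$, with a simple coroot $-\theta_q$ attached to each $q\in S'$. Put $\theta_q=0$ outside $S\cup S'$, and define $E_p$ by \eqref{eq:E}. These data form a \emph{Bethe configuration} if $E_q=0$ for all $q\in S'$. The configuration is \emph{nondegenerate} if the Jacobian matrix of these equations, with respect to the points of $S'$, is invertible.

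\begin{theo}[Reshetikhin--Varchenko \cite{RV}, Varchenko \cite{Va1,Va2}]\label{th:Bethe}
Each nondegenerate Bethe configuration gives a singular vector in $\bigotimes_{p\in S}L(\theta_p)$, of weight $\sum_{p\in S\cup S'}\theta_p$, on which $H_p$ acts by $E_p$. The vectors given by distinct nondegenerate configurations are linearly independent.
\end{theo}

The weights $\theta_p$, $p\in S$, are arbitrary here. The independence holds because the vectors are orthogonal for the Shapovalov form, and the square of each is a nonzero multiple of the Jacobian determinant.

\subsection{Transversality implies nondegeneracy}

For dominant weights in type A, the multiplicity of a Bethe configuration is compared with an intersection multiplicity on a Grassmannian in \cite{BMV}. We need the following statement on $G/B$.

\begin{prop}\label{prop:nondeg}
Let $\varphi$ be a rigid horizontal curve, unramified outside $S\cup\{\infty\}$, and let $z\in G/B$. Assume that:
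\begin{enumerate}
\item $\ell(x_q)\leq1$ for all $q\in\CC\setminus S$;
\item the cells $X^{x_p}(\varphi(p))$, for $p\in S\cup\{\infty\}$, meet transversally at $z$, and their codimensions add up to $\dim G/B$.
\end{enumerate}
Then $S'=\{q\in\CC\setminus S: x_q\neq1\}$, with the weights $\theta_q$, is a nondegenerate Bethe configuration.
\end{prop}

\begin{proof}
Since $s_i\cdot0=-\alpha_i^\vee$, Lemma~\ref{lem:E} shows that $S'$ is a Bethe configuration. Translate so that $z=B$ and $\varphi=yB^-$. Let $\fb_p$ be the Lie algebra of the stabilizer of $\varphi(p)$, and let $\fu_p$ be its nilradical. The conormal space of $X^{x_p}(\varphi(p))$ at $z$ is $(\fb+\fb_p)^\perp=\fu\cap\fu_p$. So (ii) says that
\begin{equation}\label{eq:direct}
\fu=\bigoplus_{p\in S\cup\{\infty\}}\fu\cap\fu_p .
\end{equation}

Suppose that the points $q+\eps\dot q$, for $q\in S'$, satisfy the Bethe equations. We must show that every $\dot q$ is zero. Moving the points in \eqref{eq:Psi} replaces $\Psi_j$ by $\Psi_j^\eps=(1+\eps\kappa_j)\Psi_j$, where
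\[
\kappa_j=-\sum_{q\in S'}\frac{\langle\alpha_j,\theta_q\rangle\,\dot q}{t-q}.
\]
The map $y_\eps=(1+\eps\Xi)y$ solves $y_\eps^{-1}y_\eps'=\sum_j\Psi_j^\eps e_j$ exactly when $\Xi$ is a local primitive of the rational $\fu$-valued form
\[
\omega=\Ad(y)\Big(\sum_j\kappa_j\Psi_je_j\Big)dt .
\]

\smallskip
\noindent\emph{The form $\omega$ has no residues.} Let $q\in S'$, with $\theta_q=-\alpha_i^\vee$. The Bethe equation at $q+\eps\dot q$ says that $\Psi_i^\eps$ has zero residue there. By Lemma~\ref{lem:remove}, with $s=t-q-\eps\dot q$, the map $y_\eps$ is single-valued near $q$. So $\omega$ has zero residue at $q$.

Now let $p\in S\cup\{\infty\}$, and use the notation of Lemma~\ref{lem:local}. The $\kappa_j$ are holomorphic at $p$, so that lemma gives
\begin{equation}\label{eq:omega}
\omega=\Ad(gs^\mu)\big(\Theta_0(s)\big)\frac{ds}{s},
\end{equation}
where $\Theta_0$ is holomorphic with values in $\Ad(\dot x)\fu$. As $\mu$ is strictly dominant, the components of $\Ad(g^{-1})\omega$ along positive roots are holomorphic. Hence the residue at $p$ lies in $\fu\cap\fu_p$. The residues add up to zero, so \eqref{eq:direct} shows that they all vanish. We may therefore take $\Xi$ rational, with values in $\fu$.

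\smallskip
\noindent\emph{The curve $\varphi_\eps=y_\eps B^-$ has the same ramification as $\varphi$.} This is clear outside $S\cup S'\cup\{\inf\mkern-1mu\}$ with $\inf$ read as the point $\infty$, and Lemma~\ref{lem:remove} gives it on $S'$. Near $p\in S\cup\{\infty\}$, termwise integration of \eqref{eq:omega} gives $\Xi=\Xi_p+\Ad(gs^\mu)\Theta$, with $\Xi_p\in\fu$ constant and $\Theta$ holomorphic. Write $(1+\eps\Theta)\tilde kB^-=\tilde k_\eps B^-$, with $\tilde k_\eps$ holomorphic and $U(\CC[\eps])$-valued. Then
\[
\varphi_\eps(s)=(1+\eps\Xi_p)\,g\,\big(s^\mu\tilde k_\eps s^{-\mu}\big)B^- .
\]
The factor $s^\mu\tilde k_\eps s^{-\mu}$ is holomorphic and equals $1$ at $s=0$. Its $e_j$-coordinate is divisible by $s^{\langle\alpha_j,\mu\rangle}$, and the quotient is a unit because it is one modulo $\eps$. So $\varphi_\eps$ has ramification $\Lambda_p$ at $p$, and
\[
\varphi_\eps(p)=(1+\eps\Xi_p)\varphi(p).
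\]

\smallskip
\noindent\emph{Conclusion.} By rigidity, $\varphi_\eps=(1+\eps\xi)\varphi$ for some $\xi\in\fg$. The last formula shows that $\xi\in\fb+\fb_p$ for all $p\in S\cup\{\infty\}$. By \eqref{eq:direct}, $\xi$ is orthogonal to $\fu$, so $\xi\in\fb$. Translation by an element of $B(\CC[\eps])$ multiplies each $\Psi_j$ by a constant. Hence each $\kappa_j$ is constant, and every $\dot q$ vanishes.
\end{proof}

\section{General position}

Fix the data of Theorem~\ref{th:main}. We may assume that the left side of the inequality is nonzero. Then $\ell(w)=\sum_i\ell(u_i)$, and
\[
\gamma:=\lambda_1+\dots+\lambda_n-\nu=\beta_1+\dots+\beta_l
\]
for some simple coroots $\beta_1,\dots,\beta_l$.

Let $\F=(G/B^-)^{n+1}$. For $F=(F_1,\dots,F_n,F_\infty)\in\F$, set
\[
Z(F)=X^{u_1}(F_1)\cap\dots\cap X^{u_n}(F_n)\cap X^{w_0w}(F_\infty).
\]
By Kleiman's theorem, there is a dense $G$-stable Zariski open set $\F^\circ\subset\F$ over which this intersection is transverse and has $c$ points.

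Let $\Pol$ be the vector space of tuples $P=(P_1,\dots,P_r)$ of polynomials of degree at most $N$. For general $P$, these polynomials have $rN$ distinct roots altogether, none of them in $\{1,\dots,n\}$. For such $P$, let $S_P\subset\CC$ consist of these roots and the points $1,\dots,n$. A horizontal curve has \emph{type $P$} if its ramification is
\[
\lambda_i\text{ at }i\in\{1,\dots,n\},\qquad\varpi_j\text{ at each root of }P_j,\qquad(\nu+N\rho)^*\text{ at }\infty,
\]
and zero elsewhere. For such a curve, put $F(\varphi)=(\varphi(1),\dots,\varphi(n),\varphi(\infty))$, and let $z_\infty$ be the only point of $X^{w_0}(\varphi(\infty))$.

\begin{prop}\label{prop:general}
For $N$ large enough, there is a dense Zariski open subset of $\Pol$ such that, for $P$ in this subset, every curve $\varphi$ of type $P$ has the following properties.
\begin{enumerate}
\item For $z=z_\infty$, we have $x_p=1$ on $S_P$ and $\ell(x_p)\leq1$ on $\CC\setminus S_P$.
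\item The tuple $F(\varphi)$ lies in $\F^\circ$. For each $z\in Z(F(\varphi))$, we have $x_p=1$ at the roots of the $P_j$ and $\ell(x_p)\leq1$ on $\CC\setminus S_P$.
\end{enumerate}
\end{prop}

\subsection{Proof of assertion (i)}

Take $z=z_\infty$. Call $p\in\CC$ a \emph{pole} if $x_p\neq1$. For a pole, $\gamma_p=\Lambda_p-\theta_p$ is a nonzero sum of simple coroots, and \eqref{eq:sum} gives $\sum_p\gamma_p=\gamma$. So there are at most $l$ poles. Up to a constant,
\begin{equation}\label{eq:R}
\Psi_j=P_jR_j,\qquad R_j=\prod_{i=1}^n(t-i)^{\langle\alpha_j,\lambda_i\rangle}\prod_{p\text{ pole}}(t-p)^{-\langle\alpha_j,\gamma_p\rangle}.
\end{equation}

For each pole, record $x_p$, and record whether $p$ is a given point of $\{1,\dots,n\}$, a root of a given $P_i$, or outside $S_P$. There are finitely many possible patterns, and they do not depend on $N$. Fix a pattern and the locations of the poles. This fixes the $R_j$. We count the conditions imposed on the Taylor coefficients of $P$ at a pole $p$.

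Choose $j$ with $x_p\alpha_j<0$. Then $\ord_p\Psi_j=-k-1$, where $k=-\langle x_p\alpha_j,\Lambda_p+\rho\rangle\geq1$. As $\Psi_j$ is the derivative of the $e_j$-coordinate of $y$, it has zero residue. This expresses the Taylor coefficient of $P_j$ of order $k+\ord_pP_j$ in terms of the lower ones. There are three cases.

\begin{itemize}
\item If $p\in\{1,\dots,n\}$, we have one condition, and the location of $p$ is not a parameter.
\item If $p$ is a root of $P_i$, then $P_i(p)=0$ is a second, independent condition.
\item If $p\notin S_P$, then $E_p=0$ by Lemma~\ref{lem:E}. This prescribes the value of
\[
\sum_i(\gamma_p,\varpi_i)\,P_i'(p)/P_i(p).
\]
The equation can be solved for $P_i'(p)$ whenever $\alpha_i^\vee$ occurs in $\gamma_p$. So it is a second, independent condition, unless $k=1$ and $\gamma_p$ is a multiple of $\alpha_j^\vee$. In that case $\langle\alpha_j,\gamma_p\rangle=k+1=2$, so $\gamma_p=\alpha_j^\vee$ and $x_p=s_j$.
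\end{itemize}

The orders of the Taylor coefficients involved are bounded independently of $N$. For large $N$, these coefficients at the various poles are independent linear forms on $\Pol$, by Hermite interpolation. Each pole thus imposes at least as many conditions as its location has parameters. It imposes strictly more unless $p\notin S_P$ and $\ell(x_p)=1$. Hence each pattern violating (i) occurs only for $P$ in a proper closed subset of $\Pol$. \qed

\subsection{Moving the curve}

By (i) and \eqref{eq:R}, the curves of general type $P$ can be parametrized as follows. Let $\mathbf t=(t_1,\dots,t_l)$ be distinct points of $\CC\setminus\{1,\dots,n\}$. Define $R_j$ by \eqref{eq:R}, with poles $t_a$ and $\gamma_{t_a}=\beta_a$. Let $\Pol_{\mathbf t}\subset\Pol$ be the subspace on which the functions $P_jR_j$ have no residues. For large $N$ it has codimension $l$. For $P\in\Pol_{\mathbf t}$, define $y_P$ by
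\[
y_P^{-1}y_P'=\sum_jP_jR_je_j,\qquad y_P(1)=1 .
\]

By interpolation, $\Pol_{\mathbf t}$ contains a tuple $P^0$ of degree at most $2l+1$ with all $P^0_j(t_a)\neq0$. Under this open condition, $y_P$ is single-valued by Lemma~\ref{lem:remove}. By continuity it is single-valued for all $P\in\Pol_{\mathbf t}$. Its coordinates are therefore obtained by repeated integration of rational functions without residues. They are rational in $t$, depend algebraically on $(\mathbf t,P)$, and have poles at the $t_a$ of order bounded independently of $N$.

For general $P\in\Pol$, every curve of type $P$ is a $G$-translate of $\varphi_P=y_PB^-$, for some $\mathbf t$ with $P\in\Pol_{\mathbf t}$. After this translation, $z_\infty=B$ and the tuple of flags is
\begin{equation}\label{eq:F}
F_P=\big(B^-,\,y_P(2)B^-,\dots,y_P(n)B^-,\,\dot w_0B^-\big).
\end{equation}

Put $Y=\prod_a(t-t_a)$. Fix $M\geq2$, independent of $N$ and $\mathbf t$, such that the $\fu$-valued functions
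\[
f_j=Y^MR_j\Ad(y_P)e_j
\]
are polynomials for all $P\in\Pol_{\mathbf t}$. If $\deg Q_j\leq N-Ml$, then $\dot P=(Y^MQ_j)_j$ lies in $\Pol_{\mathbf t}$. The variation of $y_P$ in this direction is given by
\begin{equation}\label{eq:var}
\dot y_P(q)\,y_P(q)^{-1}=I_q(Q):=\int_1^q\sum_jQ_jf_j\,dt .
\end{equation}
The following lemma is a controllability statement of the kind familiar in sub-Riemannian geometry.

\begin{lemma}\label{lem:control}
For $N$ large enough, the following holds for every $\mathbf t$ and every $p\in\CC\setminus\{1,\dots,n\}$. If $P\in\Pol_{\mathbf t}$, and each $P_j$ is nonzero of degree at most $2l+1$, then the linear map
\[
Q\longmapsto\big(I_2(Q),\dots,I_n(Q),I_p(Q),Q(p)\big)\in\fu^n\times\CC^r
\]
is surjective.
\end{lemma}

\begin{proof}
The degrees of the $f_j$ are at most some $b$ independent of $N$, $\mathbf t$ and $P$. Suppose that the linear form given by $\xi_2,\dots,\xi_n,\xi_p\in\fu^*$ and $(a_j)\in\CC^r$ vanishes on the image. Fix $j$, take $Q_j=A^{(b+1)}$ for a polynomial $A$, and let the other components of $Q$ be zero. Integration by parts gives
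\[
\xi_q(I_q(Q))=\Big[\sum_{i=0}^b(-1)^iA^{(b-i)}\,\xi_q(f_j)^{(i)}\Big]_1^q .
\]
If $N\geq Ml+(n+1)(b+2)$, the derivatives of $A$ of orders $0,\dots,b+1$ at the points $1,\dots,n,p$ can be chosen freely. Hence $a_j=0$, and all derivatives of the polynomial $\xi_q(f_j)$ vanish at $q$. So $\xi_q(f_j)=0$.

Thus $\xi_q\circ\Ad(y_P(t))$ vanishes on $\fg_1$ for all $t$. If it vanishes on $\fg_k$ for all $t$, differentiation shows that it vanishes on $[\sum_jP_jR_je_j,\fg_k]$. By \eqref{eq:sl2}, this space is $\fg_{k+1}$ for general $t$. By induction, $\xi_q=0$.
\end{proof}

\subsection{Proof of assertion (ii)}

The variety of pairs $(\mathbf t,P)$ with $P\in\Pol_{\mathbf t}$ has the same dimension as $\Pol$. The pairs for which $F_P$ and $\varphi_P$ violate (ii) form a constructible subset. It therefore suffices to fix $\mathbf t$ and to prove (ii) for general $P\in\Pol_{\mathbf t}$.

First let $p\in\CC\setminus\{1,\dots,n,t_1,\dots,t_l\}$, and consider
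\[
\operatorname{ev}_p:\Pol_{\mathbf t}\longrightarrow U^{n-1}\times U\times\CC^r,\qquad
P\longmapsto\big(y_P(2),\dots,y_P(n);\,y_P(p);\,P(p)\big).
\]
Since $y_{aP}=a^\rho y_Pa^{-\rho}$ for $a\in\CC^*$, the locus where $\operatorname{ev}_p$ is not a submersion is a closed cone. By Lemma~\ref{lem:control}, this cone meets the plane
\[
\{P: P_1=\dots=P_r=(a+a't)Y^2,\ \ a,a'\in\CC\}
\]
only at the origin. So it has codimension at least two. In particular, $\operatorname{ev}_p$ is dominant. The $G$-translates of the tuples \eqref{eq:F} are therefore dense in $\F$, and $F_P\in\F^\circ$ for general $P$.

For given $z$, the flags $F'$ such that $z\in X^x(F')$ form a set of codimension $\ell(x)$ in $G/B^-$. Suppose that $F_P\in\F^\circ$. A failure of (ii) at $p$ means that, for one of the finitely many $z\in Z(F_P)$, either $\ell(x_p)\geq2$, or $\ell(x_p)=1$ and some $P_j(p)$ vanishes. These conditions have codimension at least two in the target of $\operatorname{ev}_p$. Since $\operatorname{ev}_p$ is a submersion outside codimension two, they have codimension at least two in $\Pol_{\mathbf t}$. As $p$ varies in a curve, a general $P$ has no failure at any such $p$.

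It remains to treat $p=t_a$. Say $\beta_a=\alpha_i^\vee$, and restrict to the open set of $\Pol_{\mathbf t}$ where no $P_j$ vanishes at a point of $\mathbf t$. By Lemmas~\ref{lem:remove} and~\ref{lem:local}, the point $\varphi_P(t_a)$ lies in the codimension one orbit $U\dot s_iB^-/B^-$, and it depends holomorphically on $P$. By \eqref{eq:var} and continuity, its variation is the action of $I_{t_a}(Q)\in\fu$. Lemma~\ref{lem:control}, applied at $P^0$, shows that
\[
P\longmapsto\big(y_P(2),\dots,y_P(n);\,\varphi_P(t_a)\big)\in U^{n-1}\times U\dot s_iB^-/B^-
\]
is dominant. A general point of this orbit avoids any given subset of codimension two in $G/B^-$. Hence, for general $P$, we have $\ell(x_{t_a})\leq1$ for every $z\in Z(F_P)$. \qed

\section{Proof of Theorem~\ref{th:main}}

Fix $N$ as in Proposition~\ref{prop:general}, and set
\[
A=\bigotimes_{i=1}^nL(\lambda_i),\qquad A'=\bigotimes_{i=1}^nL(u_i^{-1}\cdot\lambda_i),\qquad D=\bigotimes_{j=1}^rL(\varpi_j)^{\otimes N}.
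\]
Let $V$ be the space of singular vectors of weight $\nu+N\rho$ in $A\otimes D$. Let $V'$ be the space of singular vectors of weight $w^{-1}\cdot(\nu+N\rho)$ in $A'\otimes D$. Both are finite-dimensional. Attach the factors of $A$ and $A'$ to the points $1,\dots,n$, and the factors $L(\varpi_j)$ to the roots of $P_j$. The Hamiltonians $H_p$, for $p\in S_P$, then act on $V$ and on $V'$.

\subsection{Comparing two spectra}

\begin{lemma}\label{lem:divide}
Suppose that $S_P\subset\RR$, and let $H$ be a linear combination of the $H_p$. Then the $c$-th power of the characteristic polynomial of $H$ on $V$ divides its characteristic polynomial on $V'$.
\end{lemma}

\begin{proof}
Divisibility of monic polynomials of given degrees is a closed condition. So we may move the real roots slightly and assume that Proposition~\ref{prop:general} applies. By Theorem~\ref{th:Ryb}, there are $\dim V$ orbits of curves of type $P$, all rigid. Choose one curve $\varphi$ in each.

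Proposition~\ref{prop:nondeg} applies to $(\varphi,z_\infty)$, since one of the cells is a point and the others are open. By Theorem~\ref{th:Bethe} and \eqref{eq:sum}, we get a joint eigenvector in $V$. The proposition also applies to $(\varphi,z)$ for each of the $c$ points $z\in Z(F(\varphi))$. In this case the weights on $S_P$ are the $u_i^{-1}\cdot\lambda_i$ and the $\varpi_j$, and we get a joint eigenvector in $V'$.

By Lemma~\ref{lem:E}(ii), within each of these two families, distinct pairs give distinct Bethe configurations. So the first family of vectors is a basis of $V$, and the second is linearly independent in $V'$. By Lemma~\ref{lem:E}(i), the eigenvalues depend only on $\varphi$. The lemma follows.
\end{proof}

\subsection{Removing the extra points}

Normalize the Casimir operator of $\fg^\vee$ so that it acts on $L(\theta)$ by
\[
C(\theta)=(\theta+\rho,\theta+\rho)-(\rho,\rho).
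\]
This number is invariant under the dot action. Let $C_1$ be the Casimir operator of the module $A$ or $A'$, and let $C_2$ be that of $D$. They act on $V$ and $V'$, and they commute.

Place the roots of the $P_j$ at $\zeta_k+R$, where $\zeta_1,\dots,\zeta_{rN}$ are fixed distinct real numbers and $R\to+\infty$. For $a,b\in\CC$,
\[
2a\sum_{i=1}^n iH_i+2b\sum_k\zeta_kH_{\zeta_k+R}
=2a\sum_{i<i'}\Omega_{ii'}+2b\sum_{k<k'}\Omega_{kk'}+O(1/R).
\]
The limit is $aC_1+bC_2$ minus the scalar $a\sum_iC(\lambda_i)+bN\sum_jC(\varpi_j)$. This scalar is the same on $V$ and on $V'$. So the conclusion of Lemma~\ref{lem:divide} holds for $aC_1+bC_2$. Taking $(a,b)$ general, we obtain
\begin{equation}\label{eq:final}
c\,\dim V_0\leq\dim V_0',
\end{equation}
where $V_0\subset V$ and $V'_0\subset V'$ are the joint generalized eigenspaces of $(C_1,C_2)$ for the eigenvalue $(C(\nu),C(N\rho))$.

We compute these spaces by the usual argument behind Jantzen's translation principle \cite{Jan}. The eigenspace of $C_2$ in $D$ for the eigenvalue $C(N\rho)$ is the Cartan component $L(N\rho)$. Let $M(\theta)$ denote the Verma module of highest weight $\theta$, and put
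\[
J=M\big(w^{-1}\cdot(\nu+N\rho)\big)\otimes L(N\rho)^* .
\]
Then $V_0'$ is the generalized $C(\nu)$-eigenspace of $C_1$ in
\[
\Hom_{\fg^\vee}\big(M(w^{-1}\cdot(\nu+N\rho)),\,A'\otimes L(N\rho)\big)=\Hom_{\fg^\vee}(J,A').
\]
Hence $V'_0=\Hom_{\fg^\vee}(J_0,A')$, where $J_0$ is the direct summand of $J$ on which the Casimir operator has generalized eigenvalue $C(\nu)$.

The module $J$ is filtered by the Verma modules $M(w^{-1}\cdot(\nu+\beta))$, where $N\rho-\beta$ runs over the weights of $L(N\rho)$, with multiplicity. Each $\beta$ is a sum of positive coroots, and $\beta=0$ occurs once. For $\beta\neq0$,
\[
C(\nu+\beta)-C(\nu)=2(\nu+\rho,\beta)+(\beta,\beta)>0 .
\]
Therefore $J_0=M(w^{-1}\cdot\nu)$, and
\[
\dim V_0'=m(u_1^{-1}\cdot\lambda_1,\dots,u_n^{-1}\cdot\lambda_n;\,w^{-1}\cdot\nu).
\]
The same computation, with $A$ in place of $A'$ and $w=1$, gives $\dim V_0=m(\lambda_1,\dots,\lambda_n;\nu)$. Now \eqref{eq:final} is the assertion of Theorem~\ref{th:main}. \qed

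\section{Proofs of Theorem~\ref{th:bound} and of the corollaries}\label{sec:pfcoro}

\begin{proof}[Proof of Corollary~\ref{cor:Horn} and Theorem~\ref{th:bound}]
The only singular vectors of a simple module $L(\theta_1)$ are the multiples of its highest weight vector $v_1$. Consider a nonzero singular vector of $L(\theta_1)\otimes L(\theta_2)$, and a component whose weight in the first factor is maximal. This component is singular in the first factor, so it lies in $v_1\otimes L(\theta_2)$. Thus the projection to $v_1\otimes L(\theta_2)$ is injective on singular vectors, and
\[
m(\theta_1,\theta_2;\theta)\leq\dim L(\theta_2)_{\theta-\theta_1}\leq\K(\theta_1+\theta_2-\theta).
\]
Since $x^{-1}\cdot\lambda=x^{-1}\lambda-\sum_{\alpha\in\Phi(x)}\alpha^\vee$, Theorem~\ref{th:main} gives the inequality of Corollary~\ref{cor:Horn}. The case $\lambda=\mu=\nu=0$ is Theorem~\ref{th:bound}.

Finally, fix $\gamma$ in the coroot lattice. If $\lambda$ and $\mu$ are far enough from the walls, Steinberg's formula reduces to $m(\lambda,\mu;\lambda+\mu-\gamma)=\K(\gamma)$. So every value of $\K$ is attained with $u=v=w=1$.
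\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one}]
The support of a coroot is connected. So only simple coroots can occur in a partition of $\delta_{uv}^w$, and $\K(\delta_{uv}^w)=1$.

Suppose that $\Phi(w)=\Phi(u)\sqcup\Phi(v)$. The defect is zero, so $c_{uv}^w\leq1$. The conormal space of $X^x(\dot x^{-1}B^-)$ at the point $B$ is $\bigoplus_{\alpha\in\Phi(x)}\fg_\alpha$. For $x=u,v,w_0w$, these spaces have direct sum $\fu$. The three cells thus have a transverse isolated common point. It persists under small translations, so $c_{uv}^w\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
By the Poincar\'e--Birkhoff--Witt theorem, $\K(\delta_{uv}^w)$ is the dimension of the span of the words in the simple root vectors of $\fg^\vee$ in which the $i$-th letter occurs $d_i$ times. Suppose that two such words have the same subword in the letters $i,j$, for every edge $i\sim j$. The first letter of one word can then be moved to the front of the other, past letters that commute with it. By induction, the two words are equal in the enveloping algebra. Counting the possible subwords gives the first inequality. The second holds because $\binom{d_i+d_j}{d_i}\leq2^{d_i+d_j}$ and each vertex has at most three neighbours.
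\end{proof}

\begin{thebibliography}{RSSS06}

\bibitem[Bel04]{Bel} P.~Belkale, \emph{Invariant theory of $\mathrm{GL}(n)$ and intersection theory of Grassmannians}, Int. Math. Res. Not. (2004).

\bibitem[BK06]{BK} P.~Belkale and S.~Kumar, \emph{Eigenvalue problem and a new product in cohomology of flag varieties}, Invent. Math. 166 (2006), 185--228.

\bibitem[BMV05]{BMV} P.~Belkale, E.~Mukhin and A.~Varchenko, \emph{Multiplicity of critical points of master functions and Schubert calculus}, arXiv:math/0503132.

\bibitem[BS00]{BS} A.~Berenstein and R.~Sjamaar, \emph{Coadjoint orbits, moment polytopes, and the Hilbert--Mumford criterion}, J. Amer. Math. Soc. 13 (2000), 433--466.

\bibitem[DR17a]{DR1} I.~Dimitrov and M.~Roth, \emph{Cup products of line bundles on homogeneous varieties and generalized PRV components of multiplicity one}, Algebra Number Theory 11 (2017).

\bibitem[DR17b]{DR2} I.~Dimitrov and M.~Roth, \emph{Intersection multiplicity one for classical groups}, arXiv:1707.06840.

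\bibitem[FR23]{FR} L.~Francone and N.~Ressayre, \emph{Intersection multiplicity one for the Belkale--Kumar product in $G/B$}, arXiv:2312.02574.

\bibitem[Fre04]{Fr1} E.~Frenkel, \emph{Opers on the projective line, flag manifolds and Bethe Ansatz}, Mosc. Math. J. 4 (2004); arXiv:math/0308269.

\bibitem[Fre05]{Fr2} E.~Frenkel, \emph{Gaudin model and opers}, Progr. Math. 237, Birkh\"auser, 2005; arXiv:math/0407524.

\bibitem[Jan79]{Jan} J.~C.~Jantzen, \emph{Moduln mit einem h\"ochsten Gewicht}, Lecture Notes in Math. 750, Springer, 1979.

\bibitem[MTV09]{MTV} E.~Mukhin, V.~Tarasov and A.~Varchenko, \emph{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. 22 (2009).

\bibitem[MV05]{MV} E.~Mukhin and A.~Varchenko, \emph{Miura opers and critical points of master functions}, Cent. Eur. J. Math. 3 (2005); arXiv:math/0312406.

\bibitem[RV95]{RV} N.~Reshetikhin and A.~Varchenko, \emph{Quasiclassical asymptotics of solutions to the KZ equations}, in Geometry, Topology, and Physics, International Press, 1995.

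\bibitem[Ric12]{Ric} E.~Richmond, \emph{A multiplicative formula for structure constants in the cohomology of flag varieties}, Michigan Math. J. 61 (2012); arXiv:0812.1856.

\bibitem[RSSS06]{RSSS} J.~Ruffo, Y.~Sivan, E.~Soprunova and F.~Sottile, \emph{Experimentation and conjectures in the real Schubert calculus for flag manifolds}, Experiment. Math. 15 (2006); arXiv:math/0507377.

\bibitem[Ryb20]{Ryb} L.~Rybnikov, \emph{A proof of the Gaudin Bethe Ansatz conjecture}, Int. Math. Res. Not. (2020); arXiv:1608.04625.

\bibitem[Var06]{Va1} A.~Varchenko, \emph{Bethe ansatz for arrangements of hyperplanes and the Gaudin model}, Mosc. Math. J. 6 (2006).

\bibitem[Var11]{Va2} A.~Varchenko, \emph{Quantum integrable model of an arrangement of hyperplanes}, SIGMA 7 (2011), 032.

\end{thebibliography}

\end{document}
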